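\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\eps}{\epsilon}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Speh}{Speh}
\DeclareMathOperator{\spr}{sp}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{subsection}

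\title[Sharp Uniform Bounds for Fixed Vectors]{Sharp Uniform Bounds for Fixed Vectors in Representations of Reductive $p$-adic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a $p$-adic field, with congruence subgroups $K_\ell$. We prove that the largest value of $\dim(\pi^{K_\ell})$ over irreducible representations $\pi$ has order exactly $q^{\ell(\dim G-\rk G)/2}$, with no condition on $p$, and we refine the upper bound in terms of the level and GK-dimension of $\pi$. For $\GL_N$ we prove $\dim(\pi^{K_\ell})\le(1+C_N/q)\,q^{\ell d_{GK}(\pi)}$, which removes the $\eps$ from a theorem of Dalal, Gerbelli-Gauthier and Marshall. We also settle their conjecture for general groups: it holds if and only if the adjoint group of $G$ is a product of Weil restrictions of groups $\PGL_n$.
\end{abstract}

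\maketitle
\tableofcontents

\section{Introduction}

Fix a finite extension $F$ of $\mathbb Q_p$. Write $\mc O$ for its integers, $\varpi$ for a uniformizer, and $q=|\mc O/\varpi|$. Let $G$ be a connected reductive $F$-group with Lie algebra $\fg$. We ask how many vectors in an irreducible representation of $G$ can be fixed by a given congruence subgroup. By Bernstein's uniform admissibility theorem \cite{Ber74}, there is a bound independent of the representation. Its size matters when one passes between counting automorphic representations and counting automorphic forms, as in \cite{MS19}.

\subsection{Invariants and Earlier Work}

\subsubsection{Towers and Levels}
By a \emph{tower} in $G$ we mean a decreasing sequence $(K_\ell)_{\ell\ge1}$ of compact open subgroups such that, for some lattice $\fh\subset\fg$ and some integer $c$,
\[
\exp(\varpi^{\ell+c}\fh)\subseteq K_\ell\subseteq\exp(\varpi^{\ell-c}\fh)\qquad\text{for all large }\ell.
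\]
Examples are the Moy--Prasad groups $G_{x,\ell}$ at any point $x$ of the building, and the groups $1+\varpi^\ell M_N(\mc O)$ in $\GL_N(F)$. Any two towers contain one another after a bounded shift of the index. The \emph{level} $\ell(\pi)$ of an irreducible representation is the least $\ell\ge1$ with $\pi^{K_\ell}\neq0$.

\subsubsection{GK-Dimension}
Howe \cite{How74} and Harish-Chandra \cite{HC99} showed that near $0$ the character of $\pi$ has an expansion
\begin{equation}\label{eq:LCE}
\Theta_\pi\circ\exp=\sum_O c_O(\pi)\,\widehat\mu_O .
\end{equation}
Here $O$ runs over the nilpotent $G$-orbits in $\fg$, and $\mu_O$ is a fixed invariant measure on $O$. Put
\[
d_{GK}(\pi)=\tfrac12\max\{\dim O: c_O(\pi)\ne0\},\qquad d_G=\tfrac12(\dim G-\rk G),
\]
where $\rk G$ is the absolute rank. Then $d_{GK}(\pi)\le d_G$. For a single $\pi$ and large $\ell$, $\dim(\pi^{K_\ell})$ has order $q^{\ell d_{GK}(\pi)}$, with constants depending on $\pi$.

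\subsubsection{Known Uniform Bounds}
For $G=\GL_N$, Dalal, Gerbelli-Gauthier and Marshall \cite[Thm 1.2.1]{DGM} proved that for each $\eps>0$
\begin{equation}\label{eq:DGM}
\dim(\pi^{K_\ell})\le C_\eps\, q^{\ell(d_{GK}(\pi)+\eps)}\qquad\text{for all irreducible $\pi$ and all $\ell$}.
\end{equation}
The supercuspidal case is due to Marshall--Shin \cite[Lem A.1]{MS19} and rests on a support theorem of Lapid \cite{Lap19}. Conjecture 1.3.1 of \cite{DGM} asserts \eqref{eq:DGM} for every reductive $G$ and every Moy--Prasad tower.

For arbitrary $G$ and $p$, the best bound we know of comes from Glazer, Lapid, Mao and Shusterman \cite[Cor 1.4]{GLMS}. If $G$ has compact center and split rank $r$, they show that
\begin{equation}\label{eq:GLMS}
\sum_{\pi\text{ supercuspidal}}\dim(\pi^{K_\ell})^2\ll(1+\ell)^r q^{\ell\dim G}.
\end{equation}
For an individual supercuspidal this gives the exponent $\frac12\dim G+\eps$.

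\subsection{Results}
We begin with $\GL_N$.

\begin{thm}[Theorem \ref{thm:GLN}]\label{thm:A}
There is a constant $C_N$, depending only on $N$, such that for every $F$, every irreducible representation $\pi$ of $\GL_N(F)$, and $K_\ell=1+\varpi^\ell M_N(\mc O)$ with $\ell\ge1$,
\[
\dim(\pi^{K_\ell})\le\Big(1+\frac{C_N}q\Big)\,q^{\ell d_{GK}(\pi)} .
\]
\end{thm}

Only the value of $C_N$ can be improved in this statement. Indeed, the normalized induction of the trivial character from a proper parabolic is irreducible and satisfies $\dim(\pi^{K_\ell})\ge(1+1/q)\,q^{\ell d_{GK}(\pi)}$.

The main result applies to all groups, including wildly ramified ones, in every residual characteristic.

\begin{thm}[Theorems \ref{thm:crude} and \ref{thm:refined}, Lemma \ref{lem:large}]\label{thm:B}
For every connected reductive $G$ and every tower in $G$, there is a constant $C$ such that for all irreducible $\pi$ and all $\ell\ge\ell(\pi)$,
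\[
\dim(\pi^{K_\ell})\le C\,q^{\ell(\pi)d_G+(\ell-\ell(\pi))d_{GK}(\pi)}\le C\,q^{\ell d_G}.
\]
Moreover, $\max_\pi\dim(\pi^{K_\ell})\asymp q^{\ell d_G}$.
\end{thm}

In particular, \eqref{eq:DGM} holds with $\eps=0$ for the representations with $d_{GK}(\pi)=d_G$. The conjecture asks whether, up to $\eps$, the term $\ell(\pi)d_G$ can always be replaced by $\ell(\pi)d_{GK}(\pi)$. We answer this for every group.

\begin{thm}[Theorems \ref{thm:false} and \ref{thm:true}]\label{thm:C}
Let $G$ be connected reductive, with any tower.
\begin{enumerate}[(i)]
\item If $G_{\mathrm{ad}}$ is a product of groups of the form $\Res_{E/F}\PGL_n$, then \eqref{eq:DGM} holds with $\eps=0$.
\item Otherwise, for every large $\ell$ there is an irreducible $\pi_\ell$ with
\[
d_{GK}(\pi_\ell)\le d_G-1\qquad\text{and}\qquad\dim(\pi_\ell^{K_\ell})\gg q^{\ell d_G}.
\]
Hence \eqref{eq:DGM} fails for every $\eps<1$.
\end{enumerate}
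\end{thm}

The failure is easy to see for the unit group of a division algebra, whose irreducible representations have finite but unbounded dimension. Part (ii) shows that it persists for split and quasi-split groups such as $\mathrm{Sp}_4$ and $\mathrm U_3$.

We record two consequences. The first removes the $\eps$ from \cite[Cor 1.2.2]{DGM} and gives a version for all groups.

\begin{cor}[Corollary \ref{cor:coeff}]\label{cor:D}
Uniformly in irreducible $\pi$ and nilpotent orbits $O$,
\[
|c_O(\pi)|\ll q^{\ell(\pi)(d_G-\frac12\dim O)}.
\]
For $G=\GL_N$, one may replace $d_G$ by $d_{GK}(\pi)$.
\end{cor}

The second removes the factor $(1+\ell)^r$ from \eqref{eq:GLMS} for semisimple groups. It matches the lower bound of Lapid--Shusterman quoted in \cite[\S1]{GLMS}; see also \cite{LS26}.

\begin{cor}[Corollary \ref{cor:hecke}]
If $G$ is semisimple, then the sum of $\dim(\pi^{K_\ell})^2$ over all supercuspidal $\pi$ is $O(q^{\ell\dim G})$.
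\end{cor}

\subsection{Methods}
The proof of Theorem \ref{thm:B} uses no classification or construction of representations. Howe's Kirillov theory turns $\pi$ into a nonnegative function on the cosets of a lattice $L\subset\fg$. We partition $\fg$ into \emph{windows}, on each of which the semisimple conjugacy class is constant up to a bounded error. Section \ref{sec:descent} shows that, modulo conjugation, every coset is a \emph{nonnegative} combination of cosets that each lie in one window. This attaches a window $\mc W$ to $\pi$. In Section \ref{sec:general} we deduce, for supercuspidal $\pi$ of formal degree $\deg(\pi)$, that
\[
\deg(\pi)\dim(\pi^{K_\ell})\ll q^{\ell d_G}\Delta(\mc W),
\]
where $\Delta$ is a truncated square root of the Weyl discriminant. We then prove that $\deg(\pi)\gg\Delta(\mc W)$ by showing that a fixed multiple of $\deg(\pi)$ is a positive integer divisible by a large power of $p$.

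The basic step of the descent, conjugation along a Jacobson--Morozov cocharacter, is the one used to prove Howe's finiteness theorem \cite{How74,HC99} and DeBacker's homogeneity theorem \cite{DeB02}. What we add is to carry it out uniformly around all semisimple classes while keeping track of positivity. The window of $\pi$ is a coarse substitute for the semisimple element in the tame character expansions of Kim--Murnaghan \cite{KM03}. The divisibility is read off from the Euler--Poincar\'e formula of Schneider--Stuhler \cite{SS97}; for the rationality of formal degrees see also Vign\'eras \cite{Vig90}.

Theorem \ref{thm:A} has a separate proof, in Section \ref{sec:GLN}. It follows the outline of \cite{MS19,DGM}, with one additional constraint on Whittaker functions. Section \ref{sec:HCH} treats the coefficients $c_O(\pi)$, and Section \ref{sec:conj} proves Theorem \ref{thm:C}.

\subsection{Remaining Questions}
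We do not determine the best $C_N$ in Theorem \ref{thm:A}. It is natural to ask whether the degenerate principal series maximize $\dim(\pi^{K_\ell})$ among representations with a given wavefront set. The constant in Theorem \ref{thm:B} comes from a compactness argument, and we do not control its dependence on $F$. That proof also needs $F$ to have characteristic zero.

\subsubsection*{Notational Conventions}
Representations are smooth and complex, and supercuspidal representations are irreducible. We use the same letter for an $F$-group and its group of $F$-points, and write $gY$ for the adjoint action. The absolute value with $|\varpi|=q^{-1}$ is extended to $\bar F$. Outside Section \ref{sec:GLN}, implied constants may depend on $F$, $G$, the tower and the choices made in \S\ref{ssec:lattices}. They never depend on $\pi$ or $\ell$.

\section{Background}

\subsection{Lattices}\label{ssec:lattices}
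Fix a faithful $F$-rational representation of $G$. Its trace form $B(X,Y)=\tr(XY)$ is nondegenerate on the Lie algebra of every reductive subgroup. Fix a character $\psi$ of $F$ that is trivial on $\mc O$ but not on $\varpi^{-1}\mc O$.

Let $A$ be a maximal split torus, and let $K$ be the stabilizer of a special point in the apartment of $A$ in the extended building. Then $G=KP$ for every parabolic $P$. The Lie algebra of the parahoric group scheme at this point is a $K$-stable lattice in $\fg$, and it is the direct sum of its intersections with the weight spaces of $A$; see \cite{KP23}.

Let $\fh$ be this lattice multiplied by a large power of $\varpi$. We take the power so large that Theorem \ref{thm:howe} below applies and the following hold:
\begin{itemize}
\item $[\fh,\fh]\subseteq p^3\fh$, and $\exp$ is defined and injective on $G\cdot\fh$;
\item the sets $H_\ell=\exp(\varpi^\ell\fh)$, $\ell\ge0$, are open normal pro-$p$ subgroups of $K$;
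\item $H=H_0$ fixes some chamber of the building pointwise.
\end{itemize}
Let $L=\{Y\in\fg:B(Y,\fh)\subseteq\mc O\}$. This lattice is also $K$-stable and graded by $A$, and $[\fh,L]\subseteq p^3L$. Write $|Y|$ for the norm with unit ball $L$, and $\|\cdot\|$ for operator norms. Haar measures are normalized to give $H$, $\fh$ and $L$ volume one, the last two being regarded as lattices in dual copies of $\fg$. Then $\exp:\fh\to H$ preserves measure.

We will use the identity
\begin{equation}\label{eq:exp}
\exp(\xi)Y=Y+\phi(\ad\xi)[\xi,Y],\qquad \phi(z)=(e^z-1)/z .
\end{equation}
For $\xi\in\fh$, the operator $\phi(\ad\xi)$ is an automorphism of $L$.

\subsection{Kirillov Theory}
From now on a \emph{coset} is a coset of $L$ in $\fg$.

\begin{thm}[Howe \cite{How77}; see also {\cite[\S17]{HC99}}]\label{thm:howe}
There is a bijection $\Omega\mapsto\Sigma(\Omega)$ from $K$-orbits in $\fg/L$ to $K$-orbits of irreducible representations of $H$ such that
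\[
\sum_{\sigma\in\Sigma(\Omega)}\dim(\sigma)\tr\sigma(\exp\xi)=\sum_{Y\in\Omega}\psi(B(Y,\xi))\qquad(\xi\in\fh).
\]
\end{thm}

The usual statement has $\exp(\frac12\fh)$ in place of $K$. Ours follows by grouping orbits, and includes the case $p=2$.

\begin{dfn}
Let $\mc C$ be the space of compactly supported functions on $\fg$ that are invariant under translation by $L$. Write $f\sim f'$ if $f-f'$ is a linear combination of differences $gf_0-f_0$, where $g\in G$ and both $f_0$ and $gf_0$ lie in $\mc C$. A linear functional on $\mc C$ is \emph{invariant} if it respects $\sim$.
\end{dfn}

For $f\in\mc C$, the function $\check f(\xi)=\int f(Y)\psi(-B(Y,\xi))\,dY$ is supported on $\fh$. Transport it to $H$ by $\exp$, extend it by zero to $G$, and for irreducible $\pi$ set
\[
\Lambda_\pi(f)=\tr\pi(\check f\circ\log).
\]
This functional is invariant, because $\exp$ is equivariant and injective on $G\cdot\fh$. We have
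\begin{equation}\label{eq:fixed}
\Lambda_\pi(\1_{\varpi^{-\ell}L})=\dim(\pi^{H_\ell}).
\end{equation}
By Theorem \ref{thm:howe}, $e_\Omega=\check\1_\Omega\circ\log$ projects $\pi$ onto the sum $\pi_\Omega$ of its $\sigma$-isotypic parts for $\sigma\in\Sigma(\Omega)$. Therefore
\begin{equation}\label{eq:positive}
\Lambda_\pi(\1_\fc)=\dim(\pi_\Omega)/|\Omega|\ge0\qquad\text{for every coset }\fc\in\Omega .
\end{equation}
We say that $\fc$ \emph{occurs} in $\pi$ if this number is positive. The next lemma is the intertwining principle of \cite{How74,HC99}.

\begin{lem}\label{lem:intertwine}
If $\fc$ and $\fc'$ occur in an irreducible $\pi$, then $\fc'$ meets $G\cdot\fc$.
\end{lem}

\begin{proof}
Let $\Omega,\Omega'$ be their $K$-orbits. By irreducibility there is a $g$ for which $\pi(e_{\Omega'})$ is nonzero on $\pi(g)\pi_\Omega$. So $\pi(g)\pi_\Omega$ and $\pi_{\Omega'}$ have a common constituent under $H\cap gHg^{-1}=\exp(\fh\cap g\fh)$. Pair the characters in Theorem \ref{thm:howe} over this group. We obtain $Y\in K\fc$ and $Y'\in K\fc'$ such that $\psi(B(Y'-gY,\cdot))$ is trivial on $\fh\cap g\fh$. This says that $Y'-gY\in L+gL$, so $Y'+L$ meets $g(Y+L)$.
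\end{proof}

\subsection{Singular Values}
Let $n=\dim\fg$. For $Y\in\fg$, define integers $a_1(Y)\ge\dots\ge a_n(Y)\ge0$ by
\[
([\fh,Y]+L)/L\cong\bigoplus_j\mc O/\varpi^{a_j(Y)}.
\]
They depend only on the $K$-orbit of $Y+L$. For an operator $U$ on $\fg$, let $s_j(U)$ be its distance to the operators of rank less than $j$. Then
\[
s_j(U+U')\le\max(s_j(U),\|U'\|),\qquad s_j(U'UU'')\le\|U'\|\,\|U''\|\,s_j(U).
\]
The Smith normal form gives $\|\wedge^kU\|=s_1(U)\cdots s_k(U)$ and
\begin{equation}\label{eq:as}
a_j(Y)=\log_q\max(1,s_j(\ad Y))+O(1).
\end{equation}
Finally, put
\[
\Delta(Y)=\prod_\alpha\max(1,|\alpha(Y_s)|)^{1/2},
\]
where $\alpha$ runs over all absolute roots of a Cartan subalgebra containing the semisimple part $Y_s$.

\begin{lem}\label{lem:dimsigma}
If $Y+L\in\Omega$ and $\sigma\in\Sigma(\Omega)$, then $\dim\sigma\gg\Delta(Y)$.
\end{lem}

\begin{proof}
Theorem \ref{thm:howe} at $\xi=0$ gives $|\Omega|\le[K:H](\dim\sigma)^2$. By \eqref{eq:exp}, the stabilizer of $Y+L$ in $H$ is $\exp\{\xi\in\fh:[\xi,Y]\in L\}$. Hence
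\[
|\Omega|\ge q^{\sum_ja_j(Y)}\gg\max_{k\ge0}\|\wedge^k\ad Y\|\ge\Delta(Y)^2 .
\]
The last step holds because the norm of an operator bounds its eigenvalues.
\end{proof}

\section{Descent to Narrow Cosets}\label{sec:descent}

\subsection{Windows}
Let $\bar{\mf t}$ be a Cartan subalgebra of $\fg\otimes\bar F$, with Weyl group $W_G$. Write $\spr(X)$ for the largest absolute value of an eigenvalue of $X$ in our faithful representation. On $\bar{\mf t}$ this is a $W_G$-invariant ultrametric norm, and $|\alpha(X)|\le\spr(X)$ for every root $\alpha$.

The semisimple part of $Y\in\fg$ determines a $W_G$-orbit in $\bar{\mf t}$. Let $\delta(Y,Y')$ be the distance between the orbits attached to $Y$ and $Y'$. By the ultrametric inequality, $\delta(Y,Y')\le R$ is an equivalence relation for each $R>0$.

\begin{dfn}
An \emph{$R$-window} is a class for this relation. A coset is \emph{$R$-narrow} if it is contained in a single $R$-window.
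\end{dfn}

Windows are $G$-invariant. They are measurable, since their regular semisimple parts are open. This section proves the following statement.

\begin{prop}\label{prop:descent}
There is an $R$ such that every coset $\fc$ satisfies
\[
\1_\fc\sim\sum_{j}\beta_j\1_{\fc_j}
\]
for finitely many $R$-narrow cosets $\fc_j$ and real numbers $\beta_j\ge0$.
\end{prop}

We will induct on the nonnegative integer
\[
\Phi(Y+L)=\sum_{j=1}^n(2n+1)^{n-j}a_j(Y).
\]
Say that $\fc$ \emph{can be lowered} if $\1_\fc$ is equivalent to a nonnegative combination of indicator functions of cosets with smaller $\Phi$. This property and $R$-narrowness both depend only on the $K$-orbit of $\fc$.

\subsection{A Normal Form for Sequences}
For a reductive subgroup $M$ with Lie algebra $\fm$, the form $B$ gives an $M$-stable decomposition $\fg=\fm\oplus\fm^\perp$. The next lemma removes semisimple leading terms one at a time, much as in the formal reduction of connections \cite{BV83}.

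\begin{lem}\label{lem:normal}
Let $(Y_i)$ be a sequence in $\fg$. After passing to a subsequence and replacing each term by a $K$-conjugate, we can find a connected reductive $F$-subgroup $M$ of maximal rank and write
\[
Y_i=Z_i+V_i,\qquad Z_i\text{ central in }\fm,\quad V_i\in[\fm,\fm],
\]
in such a way that $\ad Z_i$ has an inverse $S_i$ on $\fm^\perp$ with
\begin{equation}\label{eq:gap}
\|S_i\|\max(1,|V_i|)\to0,
\end{equation}
and one of the following holds:
\begin{enumerate}[(a)]
\item the $V_i$ are bounded;
\item $V_i=t_iX_i$, where $t_i\in F$, $|t_i|\to\infty$, and $X_i$ tends to an element $X\in[\fm,\fm]$ that is not semisimple.
\end{enumerate}
\end{lem}

\begin{proof}
Condition \eqref{eq:gap} is empty for $M=G$. Choose $M$ of least dimension for which it can be arranged. If (a) fails, pass to a subsequence with $V_i=t_iX_i$, $|t_i|\to\infty$, $|X_i|=1$ and $X_i\to X$. We must show that $X$ is not semisimple.

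Suppose that it is, and let $M_1$ be its connected centralizer in $M$. As $0\ne X\in[\fm,\fm]$, we have $\dim M_1<\dim M$. The action map $M\times\fm_1\to\fm$ is a submersion at $(1,X)$. After conjugating by elements of $M$ that tend to $1$, we may therefore assume that $X_i\in\fm_1$. These elements fix $Z_i$ and eventually lie in $K$.

Write $X_i=X_i'+X_i''$ with $X_i'$ central in $\fm_1$ and $X_i''\in[\fm_1,\fm_1]$. Then $X_i'\to X$ and $X_i''\to0$. Consider the new decomposition
\[
Y_i=(Z_i+t_iX_i')+t_iX_i''.
\]
On $\fm^\perp$, the inverse of $\ad(Z_i+t_iX_i')$ has norm $o(|t_i|^{-1})$ by \eqref{eq:gap}. On $\fm\cap\fm_1^\perp$ it has norm $O(|t_i|^{-1})$, because there $\ad Z_i$ vanishes and $\ad X$ is invertible. Since $\max(1,|t_iX_i''|)=o(|t_i|)$, condition \eqref{eq:gap} holds for $M_1$. This contradicts the choice of $M$.
\end{proof}

\subsection{The Two Cases}
In the next two lemmas, constants may depend on the sequence but not on $i$.

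\begin{lem}\label{lem:casea}
In case (a), there is an $R$ such that $Y_i+L$ is $R$-narrow for all large $i$.
\end{lem}

\begin{proof}
Each element of $Y_i+L$ has the form $Z_i+V$, with $V$ in a fixed bounded subset of $\fg$. For $\eta\in\fm^\perp$ put $\xi=S_i\eta$, so that $[\xi,Z_i]=-\eta$. By \eqref{eq:exp},
\[
\exp(\xi)(Z_i+V)=Z_i+V-\eta+E_i(\eta,V),
\]
where
\[
E_i(\eta,V)=\big(1-\phi(\ad S_i\eta)\big)\eta+\big(e^{\ad S_i\eta}-1\big)V.
\]
We have $\|S_i\|\to0$. So on any bounded set, $E_i$ is defined for large $i$, and both $E_i$ and its Lipschitz constant in $\eta$ tend to zero uniformly.

For large $i$, the map sending $\eta$ to the $\fm^\perp$-component of $V+E_i(\eta,V)$ is therefore a contraction of a fixed ball in $\fm^\perp$. Its fixed point conjugates $Z_i+V$ to $Z_i+V'$, where $V'\in\fm$ is bounded independently of $i$ and $V$. As $Z_i$ is semisimple and commutes with $V'$, we get $\delta(Z_i+V,Z_i)\le\spr(V')=O(1)$.
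\end{proof}

\begin{lem}\label{lem:caseb}
In case (b), $Y_i+L$ can be lowered for all large $i$.
\end{lem}

\begin{proof}
Let $X=X_s+X_{\mathrm{nil}}$ be the Jordan decomposition, so $X_{\mathrm{nil}}\neq0$. Apply the Jacobson--Morozov theorem in the centralizer of $X_s$ in $M$. It gives an $F$-cocharacter $\lambda$ of $M$ that fixes $X_s$ and acts on $X_{\mathrm{nil}}$ with weight $2$. All weights of $\lambda$ on $\fg$ lie in $[-n,n]$. Let $\mf n\subset\fg$ be the sum of the positive weight spaces, and let $P\subset G$ be the parabolic with nilradical $\mf n$.

The operator $\ad X$ is invertible on $[X_s,\fm]$ and agrees with $\ad X_{\mathrm{nil}}$ on the centralizer of $X_s$ in $\fm$. By $\mf{sl}_2$-theory,
\begin{equation}\label{eq:image}
\mf n\cap\fm\subseteq[\fm,X],\qquad \operatorname{rank}(\ad X|_\fm)>\operatorname{rank}(\ad X_s|_\fm).
\end{equation}
Also, by \eqref{eq:gap}, $\ad Y_i$ is invertible on $\fm^\perp$ for large $i$, with inverse of norm $o(|t_i|^{-1})$.

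\emph{Step 1: the conjugating element.}
Since $G=KP$, the group $P$ contains $kAk^{-1}$ for some $k\in K$. Maximal split tori of $P$ are conjugate, so $\lambda'=u\lambda u^{-1}$ takes values in $kAk^{-1}$ for some $u\in P$. The lattice $L$ is graded by $\lambda'$, and $\mf n$ is also the positive part of $\fg$ for $\lambda'$. Let $m\ge1$ be an integer, to be chosen at the end, and put $g=\lambda'(\varpi^m)$. Then
\begin{equation}\label{eq:g}
g^{-1}L\subseteq L+\mf n,\qquad\|g^{\pm1}\|\le q^{nm},\qquad g=b\,\lambda(\varpi^m),
\end{equation}
where $b=u\cdot\lambda(\varpi^m)u^{-1}\lambda(\varpi^{-m})$. Because $u\in P$, the element $b$ stays in a compact set as $m$ varies. In the rest of the proof, $i$ is large in terms of $m$, and implied constants are independent of both $i$ and $m$.

\emph{Step 2: the relation.}
Let $U\in\mf n$, and write $U=U_1+U_2$ with $U_1\in\mf n\cap\fm$ and $U_2\in\fm^\perp$. By \eqref{eq:image}, $U_1=[\zeta,X]$ for some $\zeta\in\fm$. Let $\zeta_i\in\fm^\perp$ solve $[\zeta_i,Y_i]=U_2$. Then $\xi_i=t_i^{-1}\zeta+\zeta_i$ tends to $0$, and $[\xi_i,Y_i]\to U$. By \eqref{eq:exp}, for large $i$ the element $\exp(\xi_i)\in K$ carries $Y_i+L$ to $Y_i+U+L$.

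Put $L'=L+g^{-1}L$. By \eqref{eq:g}, the finite group $L'/L$ has representatives in $\mf n$. So for large $i$ every coset in $Y_i+L'$ is $K$-conjugate to $Y_i+L$. Since $gL'=gL+L$ contains $L$, we obtain
\[
[L':L]\,\1_{Y_i+L}\sim\1_{Y_i+L'}\sim\1_{gY_i+gL+L}.
\]
It remains to show that $\Phi(Y'+L)<\Phi(Y_i+L)$ for every $Y'\in gY_i+gL+L$.

\emph{Step 3: the change in $\Phi$.}
Let $r=\dim\fm^\perp+\operatorname{rank}(\ad X_s|_\fm)$. Let $\fm''$ be a complement to $\ker(\ad X|_\fm)$ in $\fm$. The space $\fm^\perp\oplus\fm''$ has dimension at least $r+1$ by \eqref{eq:image}, and on it $|[Y_i,v]|\gg|t_i||v|$. Hence
\begin{equation}\label{eq:lower}
s_j(\ad Y_i)\gg|t_i|\qquad(j\le r+1).
\end{equation}
On the other hand, $\lambda$ fixes $Z_i$. So as $i\to\infty$ with $m$ fixed, uniformly in $Y'$,
\[
b^{-1}Y'=Z_i+t_i\big(X_s+\varpi^{2m}X_{\mathrm{nil}}+o(1)\big).
\]
This shows that $|b^{-1}Y'-Y_i|\ll|t_i|$. It also shows that $\ad(b^{-1}Y')$ is within $O(q^{-2m}|t_i|)$ of $\ad(Z_i+t_iX_s)$, an operator of rank at most $r$. We may assume that $|t_i|\ge q^{2m}$. Then \eqref{eq:as} and \eqref{eq:lower} give the first two of the estimates
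\[
a_j(Y')-a_j(Y_i)\le
\begin{cases}
O(1)&j\le r,\\
-2m+O(1)&j=r+1,\\
2nm+O(1)&j>r+1.
\end{cases}
\]
The third follows from $\|g^{\pm1}\|\le q^{nm}$ and $|Y'-gY_i|\le q^{nm}$.

Since $2n\sum_{j>r+1}(2n+1)^{n-j}<(2n+1)^{n-r-1}$, we conclude that
\[
\Phi(Y'+L)-\Phi(Y_i+L)\le-m(2n+1)^{n-r-1}+O(1).
\]
Choose $m$ so that the right side is negative.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:descent}]
We claim that, for some $R$, every coset is either $R$-narrow or can be lowered. If not, there are cosets $Y_i+L$ that cannot be lowered and are not $R_i$-narrow, with $R_i\to\infty$. Apply Lemma \ref{lem:normal} to $(Y_i)$. Case (a) contradicts Lemma \ref{lem:casea}, and case (b) contradicts Lemma \ref{lem:caseb}. This proves the claim, and the proposition follows by induction on $\Phi$.
\end{proof}

We fix such an $R$ from now on, and speak simply of windows and narrow cosets.

\section{Fixed Vector Bounds for Reductive Groups}\label{sec:general}

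\subsection{The Window of a Representation}
Let $\pi$ be irreducible. Some coset occurs in $\pi$, so by Proposition \ref{prop:descent} some narrow coset does. Let $\mc W(\pi)$ be the window that contains it. By Lemma \ref{lem:intertwine},
\begin{equation}\label{eq:meets}
\text{every coset that occurs in $\pi$ meets }\mc W(\pi).
\end{equation}
In particular, $\mc W(\pi)$ does not depend on the narrow coset chosen. On a window $\mc W$, the function $\Delta$ varies by a factor bounded in terms of $R$ and $G$. We write $\Delta(\mc W)$ for its supremum.

Until \S\ref{ssec:allreps}, assume that $G$ is semisimple. Let $\Pi(\mc W)$ be the set of classes of supercuspidal $\pi$ with $\mc W(\pi)=\mc W$, and let $\deg(\pi)$ denote the formal degree.

\begin{prop}\label{prop:plancherel}
For every window $\mc W$ and every $\ell\ge0$,
\[
\sum_{\pi\in\Pi(\mc W)}\deg(\pi)\dim(\pi^{H_\ell})\le\vol(\mc W\cap\varpi^{-\ell}L).
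\]
\end{prop}

\begin{proof}
Let $\Pi\subseteq\Pi(\mc W)$ be finite. For any $K$-orbit $\Omega$ of cosets, $\pi(e_\Omega)$ is an orthogonal projection. Schur orthogonality and Bessel's inequality give
\[
\sum_{\pi\in\Pi}\deg(\pi)\dim(\pi_\Omega)\le\|e_\Omega\|_{L^2(G)}^2=|\Omega|.
\]
By \eqref{eq:positive}, this means that $\sum_{\pi\in\Pi}\deg(\pi)\Lambda_\pi(\1_\fc)\le1$ for every coset $\fc$. Now consider the invariant functional
\[
\Lambda(f)=\int_{\mc W}f(Y)\,dY-\sum_{\pi\in\Pi}\deg(\pi)\Lambda_\pi(f).
\]
A narrow coset $\fc$ is either contained in $\mc W$ or disjoint from it. In the first case we have just shown that $\Lambda(\1_\fc)\ge0$. In the second, $\Lambda(\1_\fc)=0$ by \eqref{eq:meets}. Proposition \ref{prop:descent} then gives $\Lambda(\1_\fc)\ge0$ for all cosets. Sum over the cosets in $\varpi^{-\ell}L$ and use \eqref{eq:fixed}.
\end{proof}

\begin{lem}\label{lem:volume}
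Uniformly in $\mc W$ and $\ell$, we have $\vol(\mc W\cap\varpi^{-\ell}L)\ll q^{\ell d_G}\Delta(\mc W)$. The number of windows that meet $\varpi^{-\ell}L$ is $O(q^{\ell\rk G})$.
\end{lem}

\begin{proof}
Let $T$ run over representatives of the finitely many conjugacy classes of maximal tori, and let $D(Y)=\prod_\alpha\alpha(Y)$ on $\mf t$. By a theorem of Harish-Chandra \cite[Thm 13]{HC70}, the normalized orbital integral
\[
I(Y)=|D(Y)|^{1/2}\int_{G/T}\1_L(gY)\,dg
\]
is bounded on the regular elements of $\mf t$. The polynomial $D$ is homogeneous of degree $2d_G$, so the Weyl integration formula gives
\[
\vol(\mc W\cap\varpi^{-\ell}L)\ll\sum_T\int_{\mf t\cap\mc W}|D(Y)|^{1/2}\,q^{\ell d_G}I(\varpi^\ell Y)\,dY .
\]
Here $|D(Y)|^{1/2}\le\Delta(\mc W)$. Moreover, $\mf t\cap\mc W$ is a union of at most $|W_G|$ translates of the lattice $\mf t_R=\{Y\in\mf t:\spr(Y)\le R\}$. This proves the first claim.

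A window that contains $Y\in\varpi^{-\ell}L$ also contains $Y_s$. It therefore contains a translate $Y'+\mf t_R$ in one of the $\mf t$, with $\spr(Y')\ll q^\ell$. There are $O(q^{\ell\rk G})$ such translates.
\end{proof}

\subsection{Formal Degrees and Supercuspidals}

\begin{prop}\label{prop:degree}
Every supercuspidal $\pi$ satisfies $\deg(\pi)\gg\Delta(\mc W(\pi))$.
\end{prop}

\begin{proof}
Choose representatives $\mc F$ for the $G$-orbits of facets among the faces of a chamber fixed by $H$. Their stabilizers $G_{\mc F}$ are compact open subgroups containing $H$. Schneider and Stuhler \cite[\S III.4]{SS97} construct an Euler--Poincar\'e function that is a pseudo-coefficient of $\pi$. Its value at the identity gives
\[
\deg(\pi)=\sum_{\mc F}(-1)^{\dim\mc F}\,\frac{\dim(\pi^{U_{\mc F}})}{\vol(G_{\mc F})}.
\]
Here $U_{\mc F}$ is an open normal subgroup of $G_{\mc F}$, namely their $U^{(e)}_{\mc F}$ with $e$ large in terms of $\pi$. The volumes $\vol(G_{\mc F})=[G_{\mc F}:H]$ are integers independent of $\pi$. Let $Q$ be their product.

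Let $\sigma$ be an irreducible constituent of $\pi|_H$ of least dimension. As $H$ is pro-$p$, the dimension of each constituent is a power of $p$, and is thus divisible by $\dim\sigma$. Each space $\pi^{U_{\mc F}}$ is $H$-stable, so its dimension is also divisible by $\dim\sigma$. Hence $Q\deg(\pi)$ is an integer divisible by $\dim\sigma$. It is positive, so $\deg(\pi)\ge Q^{-1}\dim\sigma$.

Finally, a coset attached to $\sigma$ contains a point of $\mc W(\pi)$, by \eqref{eq:meets}. Lemma \ref{lem:dimsigma} at this point gives $\dim\sigma\gg\Delta(\mc W(\pi))$.
\end{proof}

When we combine the last three results, the factor $\Delta(\mc W)$ cancels.

\begin{cor}\label{cor:window}
Uniformly in $\mc W$ and $\ell$, we have $\sum_{\pi\in\Pi(\mc W)}\dim(\pi^{H_\ell})\ll q^{\ell d_G}$.
\end{cor}

\begin{cor}\label{cor:hecke}
For any tower, $\sum_{\pi\text{ supercuspidal}}\dim(\pi^{K_\ell})^2\ll q^{\ell\dim G}$.
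\end{cor}

\begin{proof}
We may take $K_\ell=H_\ell$. If $\pi^{H_\ell}\ne0$, then $\mc W(\pi)$ meets $\varpi^{-\ell}L$ by \eqref{eq:fixed} and \eqref{eq:meets}. There are $O(q^{\ell\rk G})$ such windows, and each contributes $O(q^{2\ell d_G})$.
\end{proof}

\subsection{General Representations}\label{ssec:allreps}

\begin{thm}\label{thm:crude}
Let $G$ be connected reductive, with any tower. Then $\dim(\pi^{K_\ell})\ll q^{\ell d_G}$, uniformly in irreducible $\pi$.
\end{thm}

\begin{proof}
The statement does not depend on the tower, so we use $H_\ell$. Its intersection with a connected reductive subgroup is a tower in that subgroup.

If $\pi$ is supercuspidal, its restriction to $G_{\mathrm{der}}$ is a sum of at most $[G:Z_GG_{\mathrm{der}}]<\infty$ supercuspidals. The bound then follows from Corollary \ref{cor:window} for $G_{\mathrm{der}}$.

In general, $\pi$ embeds in the representation induced from a supercuspidal $\rho$ of the Levi factor $M$ of a standard parabolic $P$. There are finitely many such $P$. Since $G=PK$ and $K$ normalizes $H_\ell$,
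\[
\dim(\pi^{H_\ell})\le|P\backslash G/H_\ell|\,\dim(\rho^{H_\ell\cap M})\ll q^{\ell\dim(G/P)}q^{\ell d_M}=q^{\ell d_G}.\qedhere
\]
\end{proof}

\section{Fixed Vector Bounds for $\GL_N$}\label{sec:GLN}

In this section, $K_\ell$ is the principal congruence subgroup of the general linear group at hand, and $n$ is an arbitrary positive integer. Implied constants depend only on their subscripts, and in particular not on $F$.

\subsection{Supercuspidals}
Marshall and Shin count Whittaker functions separately over each element of the diagonal torus. The number of relevant elements is a power of $\ell$, which causes the $\eps$ in \eqref{eq:DGM}. We show that the contributions of these elements decay geometrically. The tool is the familiar fact that characters which intertwine have the same characteristic polynomial; compare \cite[Ch.~2]{BK93}.

For $1\le m\le\ell/2$, the group $K_{\ell-m}/K_\ell$ in $\GL_n$ is abelian, with characters
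\[
\theta_X(h)=\psi\big(\varpi^{-\ell}\tr(X(h-1))\big),\qquad X\in M_n(\mc O/\varpi^m).
\]

\begin{lem}\label{lem:charpoly}
Let $\rho$ be an irreducible representation of $\GL_n(F)$. All $X$ for which $\theta_X$ occurs in $\rho$ have the same characteristic polynomial $\chi\in(\mc O/\varpi^m)[x]$.
\end{lem}

\begin{proof}
Suppose that $\theta_X$ and $\theta_{X'}$ occur, and lift $X,X'$ to $\mc M=M_n(\mc O)$. By irreducibility, there is a $g$ such that $\theta_{X'}(h)=\theta_X(g^{-1}hg)$ on $1+\varpi^{\ell-m}(\mc M\cap g\mc Mg^{-1})$. By duality, $X'-gXg^{-1}\in\varpi^m(\mc M+g\mc Mg^{-1})$. Thus some element of $X'+\varpi^m\mc M$ is conjugate to an element of $X+\varpi^m\mc M$.
\end{proof}

\begin{prop}\label{prop:cusp}
Let $\rho$ be a supercuspidal representation of $\GL_n(F)$, and put $d=n(n-1)/2$. Then $\dim(\rho^{K_\ell})\le(1+O_n(1/q))\,q^{\ell d}$.
\end{prop}

\begin{proof}
We may assume that $n\ge2$. The space $\rho^{K_1}$ is zero or an irreducible cuspidal representation of $\GL_n(\mc O/\varpi)$, by the description of depth zero supercuspidals \cite{BK93,MP96}. In the latter case its dimension is $\prod_{i=1}^{n-1}(q^i-1)\le q^d$. So assume that $\ell\ge2$.

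Realize $\rho$ in its Whittaker model for the character $u\mapsto\psi(\sum u_{i,i+1})$ of the upper unitriangular group $U$. A function $f$ in this model is determined by its restriction to the upper-left $\GL_{n-1}(F)$; see \cite[Lem 2.3.3]{DGM}. It is therefore determined by the values $f(tk)$, where $k\in\GL_{n-1}(\mc O)$ and $t=\operatorname{diag}(t_1,\dots,t_n)$ has $t_n=1$ and powers of $\varpi$ as entries. Write
\[
t_i/t_{i+1}=\varpi^{m_i-\ell}\qquad(1\le i\le n-1).
\]
Suppose that $f$ is fixed by $K_\ell$ and $f(tk)\ne0$. Invariance under $U\cap K_\ell$ forces $m_i\ge0$. Lapid's theorem \cite[\S2]{Lap19} bounds the valuation of $t_i/t_{i+1}$ by $O_n(\ell)$ on the support of $f$. Thus $0\le m_i\le c\ell$, for some $c=c(n)\ge1$.

Fix $t$. Let $\mc V_t$ be the space of functions $k\mapsto f(tk)$ on $\GL_{n-1}(\mc O)$, for $f\in\rho^{K_\ell}$. Put $m=\min(\max_im_i,\lfloor\ell/2\rfloor)$. We claim that
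\begin{equation}\label{eq:Vt}
\dim\mc V_t\le q^{\ell d}\quad\text{if }m=0,\qquad
\dim\mc V_t\le n\,q^{\ell d-\lceil m/n\rceil}\quad\text{if }m\ge1 .
\end{equation}
Use a prime to denote intersection with $\GL_{n-1}(\mc O)$. There are at most $q^{(\ell-m)d}$ double cosets $U'kK'_{\ell-m}=U'K'_{\ell-m}k$ in $\GL_{n-1}(\mc O)$. On each of them, an element of $\mc V_t$ is determined by the function $h\mapsto f(thk)$ on $K'_{\ell-m}$. This settles the case $m=0$.

Let $m\ge1$, and choose $i\le n-1$ with $m_i\ge m$. On the whole group $K_{\ell-m}$, the function $h\mapsto f(thk)$ is a combination of characters $\theta_X$ that occur in $\rho$. The Whittaker equivariance under $U\cap K_{\ell-m}$ shows that each of these $X$ has
\[
X_{a+1,a}=\varpi^{m_a},\qquad X_{b,a}=0\quad(b>a+1)
\]
in $\mc O/\varpi^m$. As $X_{i+1,i}=0$, the matrix $X$ is block upper triangular. So the characteristic polynomial of its upper-left $i\times i$ block $X_1$ divides the polynomial $\chi$ of Lemma \ref{lem:charpoly}. Consequently $\chi(X_1)=0$.

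The restriction of $\theta_X$ to $K'_{\ell-m}$ depends only on the upper-left $(n-1)\times(n-1)$ block of $X$. There are $q^{md}$ such blocks with the prescribed entries below the diagonal, and $\mc O/\varpi^m$ acts freely on them by adding scalar matrices. In one orbit, we count the scalars $z$ with $\chi(X_1+z)=0$. Lift $X_1$, $z$ and the monic polynomial $\chi$ to $\mc O$, and fix an eigenvalue $y$ of $X_1$. Then $|\chi(y+z)|\le q^{-m}$, so $y+z$ is within $q^{-m/n}$ of one of the $n$ roots of $\chi$. This confines $z$ to at most $n$ classes modulo $\varpi^{\lceil m/n\rceil}$. Hence at most $nq^{md-\lceil m/n\rceil}$ characters of $K'_{\ell-m}$ can appear, which proves \eqref{eq:Vt}.

Exactly one $t$ has $m=0$. For $1\le j\le c\ell$, at most $(j+1)^{n-1}$ elements $t$ have $\max_im_i=j$. For these, $m\ge j/(3c)$, because $\lfloor\ell/2\rfloor\ge\ell/3$. Summing \eqref{eq:Vt} and using $q\ge2$, we get
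\[
\frac{\dim(\rho^{K_\ell})}{q^{\ell d}}\le1+n\sum_{j\ge1}(j+1)^{n-1}q^{-\lceil j/(3cn)\rceil}=1+O_n(1/q).\qedhere
\]
\end{proof}

\subsection{Speh Representations and the General Case}
The passage from supercuspidals to all representations is that of \cite[\S3]{DGM}. We repeat it in order to follow the constants. For a parabolic $P\subseteq\GL_N$, the Bruhat decomposition over the residue field gives
\begin{equation}\label{eq:flag}
|P\backslash\GL_N(F)/K_\ell|=(1+O_N(1/q))\,q^{\ell\dim(\GL_N/P)}.
\end{equation}
For $\rho$ supercuspidal on $\GL_n(F)$, let $\Speh(k,\rho)$ be the unique irreducible subrepresentation of the normalized induction $\rho\times|\cdot|\rho\times\dots\times|\cdot|^{k-1}\rho$.

\begin{lem}[cf.\ {\cite[Thm 3.2.1]{DGM}}]\label{lem:speh}
We have
\[
\dim(\Speh(k,\rho)^{K_\ell})\le(1+O_{n,k}(1/q))\,q^{\ell k^2n(n-1)/2}.
\]
\end{lem}

\begin{proof}
The case $k=1$ is Proposition \ref{prop:cusp}. For $k\ge2$, the representation $\pi=\Speh(k,\rho)$ embeds in $\Speh(k-1,\rho)\times|\cdot|^{k-1}\rho$. View its vectors as functions on $\GL_{nk}(F)$ in this induced model. The functions in $\pi$ that vanish on the mirabolic subgroup form a proper subspace stable under that subgroup. This subspace is zero, because $\pi$ remains irreducible on the mirabolic \cite[Rem 3.6]{Zel80}.

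The unipotent radical of the mirabolic lies in the inducing parabolic. So a vector in $\pi$ is determined by its restriction to $\GL_{nk-1}(F)$. The inducing parabolic meets this group in a parabolic $P'$ of type $(n(k-1),n-1)$. A $K_\ell$-fixed vector is thus determined by its values at integral representatives of $P'\backslash\GL_{nk-1}(F)/K_\ell$, and these values are fixed by the level $\ell$ subgroup of $\GL_{n(k-1)}\times\GL_n$. By \eqref{eq:flag},
\[
\dim(\pi^{K_\ell})\le(1+O_{n,k}(1/q))\,q^{\ell(k-1)n(n-1)}\dim(\Speh(k-1,\rho)^{K_\ell})\dim(\rho^{K_\ell}).
\]
The lemma follows by induction, since $2(k-1)+(k-1)^2+1=k^2$.
\end{proof}

\begin{thm}\label{thm:GLN}
Every irreducible representation $\pi$ of $\GL_N(F)$ satisfies
\[
\dim(\pi^{K_\ell})\le(1+O_N(1/q))\,q^{\ell d_{GK}(\pi)}.
\]
\end{thm}

\begin{proof}
The Zelevinsky classification \cite{Zel80} realizes $\pi$ as the unique irreducible subrepresentation of a suitably ordered product $\Speh(k_1,\rho_1)\times\dots\times\Speh(k_s,\rho_s)$, with $\rho_i$ supercuspidal on $\GL_{n_i}(F)$. For these data,
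\[
d_{GK}(\pi)=\tfrac12\Big(N^2-\sum_in_ik_i^2\Big)
\]
by \cite{MW87,Var14}; see \cite[Cor 2.4.3]{DGM}. By \eqref{eq:flag} and Lemma \ref{lem:speh}, the space of $K_\ell$-fixed vectors in the product has dimension at most $(1+O_N(1/q))q^{\ell e}$, where
\[
e=\tfrac12\Big(N^2-\sum_in_i^2k_i^2\Big)+\tfrac12\sum_ik_i^2n_i(n_i-1)=d_{GK}(\pi).\qedhere
\]
\end{proof}

\section{Homogeneity and the Local Character Expansion}\label{sec:HCH}

We return to an arbitrary connected reductive $G$. Under hypotheses on $p$, DeBacker \cite{DeB02} gives a domain of validity for \eqref{eq:LCE} in terms of the depth of $\pi$. We need this only up to a bounded shift, but for all $p$. We obtain it by rescaling Howe's finiteness theorem, of which the case we use also follows from Proposition \ref{prop:descent}.

\subsection{The Range of the Expansion}
For a functional $\Lambda$ on $\mc C$, define $\mathsf D\Lambda$ by $(\mathsf D\Lambda)(f)=\Lambda(f(\varpi\,\cdot))$. The operator $\mathsf D$ preserves invariance. The homogeneity of nilpotent orbital integrals \cite{HC99} says that $\mathsf D^2\mu_O=q^{\dim O}\mu_O$. In particular,
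\begin{equation}\label{eq:mu}
\mu_O(\varpi^{-\ell}L)\asymp q^{\ell\dim O/2}.
\end{equation}

\begin{prop}\label{prop:range}
There is an integer $m$ such that, whenever $\pi$ is irreducible and $\pi^{H_r}\ne0$:
\begin{enumerate}[(i)]
\item $\dim(\pi^{H_\ell})=\sum_Oc_O(\pi)\,\mu_O(\varpi^{-\ell}L)$ for all $\ell\ge r+m$;
\item $|c_O(\pi)|\ll q^{-r\dim O/2}\dim(\pi^{H_{r+m}})$ for all $O$, uniformly in $\pi$ and $r$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $J$ be the space of invariant functionals that vanish on $\1_\fc$ for every coset $\fc$ disjoint from $G\cdot L$. It contains each $\mu_O$, because a nilpotent element can be conjugated into $L$. It is stable under $\mathsf D$, because $L\subset\varpi^{-1}L$.

We check that $J$ is finite-dimensional. Suppose that $Y+L$ is narrow and meets $G\cdot L$. Then the eigenvalues of $Y+V$, and hence $B(Y+V,Y+V)$, are bounded independently of $Y$ and of $V\in L$. By polarization $B(Y,L)$ is bounded, so $Y$ is bounded. There are thus finitely many such cosets. By Proposition \ref{prop:descent}, an element of $J$ is determined by its values on them.

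As $\pi^{H_r}\ne0$, some coset in $\varpi^{-r}L$ occurs in $\pi$. By Lemma \ref{lem:intertwine}, every coset that occurs meets $\varpi^{-r}G\cdot L$. Hence $\mathsf D^r\Lambda_\pi\in J$. Put $\nu=\sum_Oc_O(\pi)\mu_O$. The expansion \eqref{eq:LCE} says that some power of $\mathsf D$ kills $\Lambda_\pi-\nu$. Since $\mathsf D^r(\Lambda_\pi-\nu)$ lies in the finite-dimensional $\mathsf D$-stable space $J$, we get
\begin{equation}\label{eq:range}
\mathsf D^j\Lambda_\pi=\mathsf D^j\nu\qquad\text{for all }j\ge r+\dim J.
\end{equation}
Evaluating at $\1_L$ proves (i) for any $m\ge\dim J$.

The distributions $\mu_O$ are linearly independent, so there are $f_O\in C_c^\infty(\fg)$ with $\mu_O(f_O)=1$ and $\mu_{O'}(f_O)=0$ for $O'\ne O$. By homogeneity we may take $f_O\in\mc C$. Choose $m_0$ so that all the $f_O$ are supported in $\varpi^{-m_0}L$. Let $j$ be the least even integer with $j\ge r+\dim J$. By \eqref{eq:range} and the positivity \eqref{eq:positive},
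\[
|c_O(\pi)|\,q^{j\dim O/2}=|(\mathsf D^j\Lambda_\pi)(f_O)|\le\sup|f_O|\cdot\dim(\pi^{H_{j+m_0}}).
\]
This proves (ii), with $m=\dim J+m_0+1$.
\end{proof}

Fixing $\pi$ and letting $r$ grow, we recover the standard formula
\begin{equation}\label{eq:growth}
d_{GK}(\pi)=\lim_{\ell\to\infty}\ell^{-1}\log_q\dim(\pi^{K_\ell}),
\end{equation}
valid for every tower.

\subsection{Coefficients and the Refined Bound}
Fix a tower, and choose $c\ge0$ with $H_{\ell+c}\subseteq K_\ell$ for all $\ell$. Proposition \ref{prop:range} then applies with $r=\ell(\pi)+c$.

\begin{cor}\label{cor:coeff}
We have $|c_O(\pi)|\ll q^{\ell(\pi)(d_G-\dim O/2)}$. If $G=\GL_N$, then $|c_O(\pi)|\ll q^{\ell(\pi)(d_{GK}(\pi)-\dim O/2)}$.
\end{cor}

\begin{proof}
Insert Theorem \ref{thm:crude}, respectively Theorem \ref{thm:GLN}, into Proposition \ref{prop:range}(ii).
\end{proof}

\begin{thm}\label{thm:refined}
For all irreducible $\pi$ and all $\ell\ge\ell(\pi)$,
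\[
\dim(\pi^{K_\ell})\ll q^{\ell(\pi)d_G+(\ell-\ell(\pi))d_{GK}(\pi)}.
\]
\end{thm}

\begin{proof}
By Proposition \ref{prop:range}(i), \eqref{eq:mu} and Corollary \ref{cor:coeff},
\[
\dim(\pi^{K_\ell})\le\dim(\pi^{H_{\ell+c+m}})\ll\sum_{O:\,c_O(\pi)\ne0}q^{\ell(\pi)d_G+(\ell-\ell(\pi))\dim O/2}.
\]
Each orbit in the sum has $\dim O\le2d_{GK}(\pi)$.
\end{proof}

\section{Sharpness and the Conjecture}\label{sec:conj}

\subsection{Representations with Many Fixed Vectors}
The following lemma completes the proof of Theorem \ref{thm:B}.

\begin{lem}\label{lem:large}
Let $Y\in\fg$ be regular semisimple. There is an integer $c$ with the following property. For each $\ell$, the coset $\varpi^{c-\ell}Y+L$ occurs in some irreducible $\pi_\ell$, and for large $\ell$ any such $\pi_\ell$ satisfies $\dim(\pi_\ell^{K_\ell})\gg_Yq^{\ell d_G}$.
\end{lem}

\begin{proof}
Choose $c_0$ with $K_\ell\subseteq H_{\ell-c_0}$ for large $\ell$, and then $c$ with $\varpi^cY\in\varpi^{c_0}L$. Let $\Omega$ be the $K$-orbit of the coset, and let $\sigma\in\Sigma(\Omega)$. The compact induction of $\sigma$ to $G$ is finitely generated, so it has an irreducible quotient. This quotient contains $\sigma$, which proves existence. For large $\ell$, the cosets in $\Omega$ lie in $\varpi^{c_0-\ell}L$. By \eqref{eq:fixed}, \eqref{eq:positive} and Lemma \ref{lem:dimsigma},
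\[
\dim(\pi_\ell^{K_\ell})\ge\dim\sigma\gg\Delta(\varpi^{c-\ell}Y)\gg_Yq^{\ell d_G}.\qedhere
\]
\end{proof}

\subsection{Groups for Which the Conjecture Fails}
We will choose $Y$ so that no regular nilpotent orbit appears in the expansion of $\pi_\ell$. The guiding principle is that genericity is detected by a Kostant slice; see DeBacker--Reeder \cite{DR10} for a tame case.

\begin{lem}\label{lem:torus}
Let $G$ be quasi-split and adjoint, and not a product of groups $\Res_{E/F}\PGL_n$. Then $G$ has a maximal torus $T$ for which $H^1(F,T)\to H^1(F,G)$ has nontrivial kernel.
\end{lem}

\begin{proof}
By Shapiro's lemma we may assume that $G$ is absolutely simple and is not $\PGL_n$. Let $\Gamma$ be the absolute Galois group. Write $\gamma\mapsto\gamma^*$ for its action on the Dynkin diagram, and hence on the coweight lattice $P^\vee$. We use two facts.

First, every homomorphism $\Gamma\to\operatorname{Aut}(P^\vee)$ of the form $\gamma\mapsto w_\gamma\gamma^*$, with $w_\gamma\in W_G$, is the Galois action on $X_*(T)$ for some maximal torus $T\subseteq G$ \cite{Gil04,Rag04}. Second, the map $H^1(F,T)\to H^1(F,G)$ is identified with the homomorphism $(X_*(T)_\Gamma)_{\mathrm{tors}}\to\pi_1(G)_\Gamma$ \cite[\S1]{Kot86}. It is therefore enough to make the first of these groups larger than the second.

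\emph{Case 1: $-1\in W_G$.}
The splitting field of $G$ contains at most one quadratic extension of $F$. So there is a quadratic character $\omega$ of $\Gamma$ that is nontrivial on the kernel of $\gamma\mapsto\gamma^*$. Let $\gamma$ act by $\omega(\gamma)\gamma^*$. Some element acts by $-1$, and each $\gamma^*$ permutes the fundamental coweights. Hence $X_*(T)_\Gamma\cong(\Z/2)^s$, where $s\ge2$ is the number of Galois orbits on the diagram. Outside type $D$, we have $|\pi_1(G)|\le2$. In type $D$ without triality, $|\pi_1(G)|=4$ and $s\ge3$. For the triality forms, $\pi_1(G)_\Gamma=0$.

\emph{Case 2: $-1\notin W_G$ and $G$ is not split.}
Then $G$ has type ${}^2A_r$ with $r\ge2$, type ${}^2D_r$ with $r$ odd, or type ${}^2E_6$. Here $-1$ lies in the $W_G$-coset of the diagram involution. So we may let $\Gamma$ act by $\pm1$ through the quadratic splitting field. Then $X_*(T)_\Gamma\cong(\Z/2)^{\rk G}$ has at least four elements. Its quotient $\pi_1(G)_\Gamma$ is cyclic, and so has at most two.

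\emph{Case 3: $-1\notin W_G$ and $G$ is split.}
Then $G$ has type $D_r$ with $r\ge5$ odd, or type $E_6$. It has a Levi subgroup $M$ with $M_{\mathrm{ad}}$ split of type $D_4$. By Case 1, there are a maximal torus $\bar T\subset M_{\mathrm{ad}}$ and $\bar g\in M_{\mathrm{ad}}(\bar F)$ such that $\bar g^{-1}\gamma(\bar g)$ is a cocycle in $\bar T$ with nontrivial class. Let $T$ be the preimage of $\bar T$ in $M$, and lift $\bar g$ to $g\in M(\bar F)$. The cocycle $g^{-1}\gamma(g)$ has nontrivial class in $H^1(F,T)$ and trivial class in $H^1(F,G)$.
\end{proof}

\begin{lem}\label{lem:cone}
Suppose that $G_{\mathrm{ad}}$ is not a product of groups $\Res_{E/F}\PGL_n$. Then there is an open set $\mc K\subset\fg$, stable under $G$ and under scaling by $F^\times$, that contains all regular nilpotent elements and is not dense.
\end{lem}

\begin{proof}
A regular nilpotent element of $\fg$ lies in a unique Borel subalgebra, which is then defined over $F$. So if $G$ is not quasi-split, we may take $\mc K=\emptyset$.

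Otherwise, let $(e,h,f)$ be a principal $\mf{sl}_2$-triple over $F$. Let $\mc S=e+\fg^f$ be the Kostant slice, and put $\mc K=G_{\mathrm{ad}}(F)\cdot\mc S$. By \cite{Kos63}, $\mc S$ is transverse to every orbit that it meets, and no two of its points are conjugate over $\bar F$. So $\mc K$ is open, and two elements of $\mc K$ that are conjugate over $\bar F$ are conjugate under $G_{\mathrm{ad}}(F)$. The regular nilpotent elements form a single $G_{\mathrm{ad}}(F)$-orbit, so they lie in $\mc K$. Let $\rho^\vee$ be the cocharacter of $G_{\mathrm{ad}}$ with differential $h/2$. For $t\in F^\times$, the map $Y\mapsto t\,\rho^\vee(t)^{-1}Y$ preserves $\mc S$. Hence $\mc K$ is stable under scaling.

By Lemma \ref{lem:torus}, there are a maximal torus $T\subset G_{\mathrm{ad}}$ and $g\in G_{\mathrm{ad}}(\bar F)$ such that $g^{-1}\gamma(g)$ is a cocycle in $T$ with nontrivial class. Let $\mf t\subset\fg$ be the Cartan subalgebra fixed by $T$. Then $g$ maps $\mf t$ onto another Cartan subalgebra of $\fg$, by a map defined over $F$. For $Y\in\mf t^{\mathrm{reg}}$, the elements $Y$ and $gY$ are not conjugate under $G_{\mathrm{ad}}(F)$, so at most one of them lies in $\mc K$.

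Thus either $\mf t^{\mathrm{reg}}$ or $g(\mf t^{\mathrm{reg}}\cap\mc K)$ is a nonempty open set of regular elements in a Cartan subalgebra that avoids $\mc K$. The union of its $G$-conjugates is open in $\fg$ and also avoids $\mc K$.
\end{proof}

\begin{thm}\label{thm:false}
Suppose that $G_{\mathrm{ad}}$ is not a product of groups $\Res_{E/F}\PGL_n$. Then for every large $\ell$ there is an irreducible $\pi_\ell$ with $d_{GK}(\pi_\ell)\le d_G-1$ and $\dim(\pi_\ell^{K_\ell})\gg q^{\ell d_G}$.
\end{thm}

\begin{proof}
Choose a regular semisimple $Y$ outside the closure of $\mc K$, and take $\pi_\ell$ from Lemma \ref{lem:large}. For large $\ell$, the set $Y+\varpi^{\ell-c}L$ avoids $\mc K$. So $G\cdot(\varpi^{c-\ell}Y+L)$ avoids $\mc K$ as well. By Lemma \ref{lem:intertwine}, no coset contained in $\mc K$ occurs in $\pi_\ell$.

Let $O$ be a regular nilpotent orbit. It is open in the nilpotent cone. So there is a compact open subset of $\mc K$ that meets $O$ and no other nilpotent orbit. Let $f$ be its indicator function. For large $j$, the function $f(\varpi^{2j}\,\cdot)$ is the indicator of a union of cosets contained in $\mc K$. By \eqref{eq:LCE},
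\[
0=\Lambda_{\pi_\ell}(f(\varpi^{2j}\,\cdot))=c_O(\pi_\ell)\,q^{j\dim O}\mu_O(f).
\]
Hence $c_O(\pi_\ell)=0$. Every non-regular nilpotent orbit has dimension at most $2d_G-2$.
\end{proof}

\subsection{Groups for Which the Conjecture Holds}

\begin{thm}\label{thm:true}
Suppose that $G_{\mathrm{ad}}\cong\prod_i\Res_{E_i/F}\PGL_{n_i}$. Then $\dim(\pi^{K_\ell})\ll q^{\ell d_{GK}(\pi)}$, uniformly in irreducible $\pi$.
\end{thm}

\begin{proof}
The assertion does not depend on the tower, and we compute GK-dimensions by \eqref{eq:growth}. Put
\[
\tilde G=\prod_i\Res_{E_i/F}\GL_{n_i},\qquad G'=\prod_i\Res_{E_i/F}\SL_{n_i}.
\]
The assertion holds for $\tilde G$, by Theorem \ref{thm:GLN} over each $E_i$ at the levels $e(E_i/F)\ell$. The group $G'$ is the simply connected cover of the derived group of both $G$ and $\tilde G$.

Let $G_1$ be either $G$ or $\tilde G$. Take towers $K'_\ell$ in $G'$ and $Z_\ell$ in the connected center of $G_1$. The products $K_\ell=Z_\ell K'_\ell$ form a tower in $G_1$. The center and the image of $G'$ generate a subgroup of finite index in $G_1$. So an irreducible representation $\pi$ of $G_1$ restricts to a sum of boundedly many irreducible representations of $G'$, all conjugate under $G_1$. They all have GK-dimension $d_{GK}(\pi)$, because $Z_\ell$ acts trivially on $\pi$ for large $\ell$.

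Every irreducible $\pi'$ of $G'$ is contained in an irreducible $\pi$ of $\tilde G$. Fix $\ell_0$ with $Z_{\ell_0}\cap G'=1$ in $\tilde G$. After twisting by a character of $\tilde G/G'$, we may assume that $\pi$ is trivial on $Z_{\ell_0}$. Then $(\pi')^{K'_\ell}\subseteq\pi^{K_\ell}$ for $\ell\ge\ell_0$, so the assertion holds for $G'$.

Finally, for irreducible $\pi$ on $G$ we have $\pi^{K_\ell}\subseteq\pi^{K'_\ell}$. So the assertion for $G'$ implies it for $G$.
\end{proof}

\begin{thebibliography}{GLMS26}

\bibitem[BV83]{BV83} D.~G. Babbitt and V.~S. Varadarajan, \emph{Formal reduction theory of meromorphic differential equations: a group theoretic view}, Pacific J. Math. \textbf{109} (1983).

\bibitem[Ber74]{Ber74} J.~Bernstein, \emph{All reductive $p$-adic groups are tame}, Funct. Anal. Appl. \textbf{8} (1974).

\bibitem[BK93]{BK93} C.~J. Bushnell and P.~C. Kutzko, \emph{The admissible dual of $\GL(N)$ via compact open subgroups}, Ann. of Math. Stud. 129, Princeton, 1993.

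\bibitem[DGM25]{DGM} R.~Dalal, M.~Gerbelli-Gauthier and S.~Marshall, \emph{Uniform bounds and uncertainty for asymptotics of representations of $p$-adic $\GL_N$}, arXiv:2511.11063.

\bibitem[DeB02]{DeB02} S.~DeBacker, \emph{Homogeneity results for invariant distributions of a reductive $p$-adic group}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002).

\bibitem[DR10]{DR10} S.~DeBacker and M.~Reeder, \emph{On some generic very cuspidal representations}, Compos. Math. \textbf{146} (2010).

\bibitem[Gil04]{Gil04} P.~Gille, \emph{Type des tores maximaux des groupes semi-simples}, J. Ramanujan Math. Soc. \textbf{19} (2004).

\bibitem[GLMS26]{GLMS} I.~Glazer, E.~Lapid, Z.~Mao and M.~Shusterman, \emph{Linear support bounds for supercuspidal matrix coefficients of $p$-adic groups}, arXiv:2611.27688.

\bibitem[HC70]{HC70} Harish-Chandra, \emph{Harmonic analysis on reductive $p$-adic groups}, notes by G.~van Dijk, Lecture Notes in Math. 162, Springer, 1970.

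\bibitem[HC99]{HC99} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, notes by S.~DeBacker and P.~J. Sally, Jr., Univ. Lecture Ser. 16, Amer. Math. Soc., 1999.

\bibitem[How74]{How74} R.~Howe, \emph{The Fourier transform and germs of characters (case of $\GL_n$ over a $p$-adic field)}, Math. Ann. \textbf{208} (1974).

\bibitem[How77]{How77} R.~Howe, \emph{Kirillov theory for compact $p$-adic groups}, Pacific J. Math. \textbf{73} (1977).

\bibitem[KP23]{KP23} T.~Kaletha and G.~Prasad, \emph{Bruhat--Tits theory: a new approach}, Cambridge Univ. Press, 2023.

\bibitem[KM03]{KM03} J.-L. Kim and F.~Murnaghan, \emph{Character expansions and unrefined minimal $K$-types}, Amer. J. Math. \textbf{125} (2003).

\bibitem[Kos63]{Kos63} B.~Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. \textbf{85} (1963).

\bibitem[Kot86]{Kot86} R.~E. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. \textbf{275} (1986).

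\bibitem[Lap19]{Lap19} E.~Lapid, \emph{On the support of matrix coefficients of supercuspidal representations of the general linear group over a local non-archimedean field}, in Representations of reductive $p$-adic groups, Progr. Math. 328, 2019; arXiv:1802.07154.

\bibitem[LS26]{LS26} E.~Lapid and M.~Shusterman, \emph{Supercuspidal, discrete, and elliptic densities for reductive groups over non-archimedean local fields}, arXiv:2611.09555.

\bibitem[MS19]{MS19} S.~Marshall and S.~W. Shin, \emph{Endoscopy and cohomology in a tower of congruence manifolds for $U(n,1)$}, Forum Math. Sigma \textbf{7} (2019); arXiv:1804.05047.

\bibitem[MW87]{MW87} C.~M{\oe}glin and J.-L. Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. \textbf{196} (1987).

\bibitem[MP96]{MP96} A.~Moy and G.~Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. \textbf{71} (1996).

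\bibitem[Rag04]{Rag04} M.~S. Raghunathan, \emph{Tori in quasi-split groups}, J. Ramanujan Math. Soc. \textbf{19} (2004).

\bibitem[SS97]{SS97} P.~Schneider and U.~Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES \textbf{85} (1997).

\bibitem[Var14]{Var14} S.~Varma, \emph{On a result of Moeglin and Waldspurger in residual characteristic $2$}, Math. Z. \textbf{277} (2014).

\bibitem[Vig90]{Vig90} M.-F. Vign\'eras, \emph{On formal dimensions for reductive $p$-adic groups}, in Festschrift in honor of I.~I. Piatetski-Shapiro, Part I, Israel Math. Conf. Proc. 2, 1990.

\bibitem[Zel80]{Zel80} A.~V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II. On irreducible representations of $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{13} (1980).

\end{thebibliography}

\end{document}
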